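\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\height}{height}
\DeclareMathOperator{\dv}{div}
\def\PP{{\mathbb P}}
\def\Mc{{\mathcal M}}\def\Cc{{\mathcal C}}\def\Tc{{\mathcal T}}
\def\Ec{{\mathcal E}}\def\Hc{{\mathcal H}}
\def\af{{\mathfrak a}}\def\bfr{{\mathfrak b}}\def\cf{{\mathfrak c}}
\def\ff{{\mathfrak f}}\def\gf{{\mathfrak g}}\def\mm{{\mathfrak m}}
\def\qf{{\mathfrak q}}\def\wf{{\mathfrak w}}
\let\iso=\cong

\begin{document}

\title{Gorenstein biliaison and geometric Gorenstein links}
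\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13C40; Secondary 14M06, 13H10.}
\keywords{Gorenstein liaison, biliaison, geometric links, $\tau$-ideals}

\begin{abstract}
Let $S$ be a polynomial ring over an infinite field. An elementary Gorenstein biliaison between graded ideals of $S$ is a composite of two Gorenstein links, and Hartshorne asked whether these biliaisons generate even Gorenstein liaison. It is shown that they do, in every codimension. Over an algebraically closed field of characteristic $0$, evenly linked reduced schemes can be joined, through reduced schemes, by biliaisons on normal arithmetically Cohen--Macaulay varieties. Hence geometric and algebraic Gorenstein links generate the same equivalence relation on generic complete intersections. The basic operation in the proofs is the removal of a symmetric $\tau$-ideal.
\end{abstract}

\maketitle

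\section*{Introduction}

Let $K$ be an infinite field and $S=K[x_0,\ldots,x_n]$ the standard graded polynomial ring with graded maximal ideal $\mm$. Two unmixed graded ideals $I$ and $J$ of height $c$ are {\em directly linked} if $\gf:I=J$ and $\gf:J=I$ for a graded Gorenstein ideal $\gf$ of height $c$. The link is {\em geometric} if $I$ and $J$ have no common associated prime. Ideals joined by a chain of direct links are {\em linked}, and {\em evenly linked} if the chain has even length. One says that $I$ and $J$ differ by an {\em elementary biliaison} on $S/\cf$ if $\cf\subset I\cap J$ has height $c-1$, the ring $S/\cf$ is Cohen--Macaulay and generically Gorenstein, and
\[
I/\cf\iso (J/\cf)(j)\quad\text{for some integer } j.
\]
This is linear equivalence of generalized divisors, up to hypersurface sections. In this situation $I$ and $J$ are evenly linked, see \cite{KMMNP} and \cite{H2}.

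For links by complete intersections these notions fit together well. Even liaison is generated by biliaisons on complete intersections (see \cite{H2}), and between generic complete intersections one needs only geometric links (see \cite{R1} and \cite{Sch}). For Gorenstein links in codimension $c\geq 3$ both statements have been open problems. The first is Hartshorne's question whether elementary biliaisons generate even liaison, see \cite{H2} and \cite{CH}. Its analogue on a smooth quadric threefold has a negative answer (\cite{CH}, \cite{CDH}). The second is the question whether geometric links generate the same equivalence relation as arbitrary links, see \cite{KMMNP} and \cite{MN1}.

We answer the first question affirmatively for all unmixed ideals. We answer the second affirmatively for generic complete intersections, when $K$ is algebraically closed of characteristic $0$. We do not treat the second question for ideals which are only generically Gorenstein.

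The closest earlier work is that of Casanellas and Hartshorne \cite{CH}, who described biliaison in codimension two on a fixed variety by sheaves filtered by rank one Cohen--Macaulay sheaves. The corresponding description of liaison in \cite{CDH} uses sheaves of rank two. Using filtrations of the latter kind, Somasundaram \cite{So} recently linked to a complete intersection every Cohen--Macaulay ideal which is monomial or has dimension at most two. Earlier results in this direction include \cite{H1}, \cite{EHS} and \cite{MN2}. Our concern is which kinds of links are needed, and we make no Cohen--Macaulay assumption.

We use terminology of Gasanova, Herzog, Hibi and Moradi \cite{GHHM}. They call an ideal of a $0$-dimensional algebra $R$ a {\em $\tau$-ideal} if it is a homomorphic image of $\omega_R$, and they detect such ideals by dualizing the inclusion into $R$. An ideal isomorphic to the canonical dual of a given ideal is a {\em companion} of it. An ideal which is its own companion is {\em symmetric}, and every symmetric ideal is a $\tau$-ideal. In Section~1 we define a similar notion in higher dimension.

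In Section~2 we attach biliaison classes to modules over complete intersections of codimension $c-2$. Section~3 contains the basic operation. It is shown in Proposition~\ref{peel} that the biliaison class of $I$ does not change when we factor out of $S/I$ a symmetric $\tau$-ideal which is itself a complete intersection. Sections~4 and~5 provide enough ideals of this kind. By Theorem~\ref{filter}, every Cohen--Macaulay module is stably filtered by complete intersections, and these can be taken reduced if the module is generically a vector space. Finally, in Section~6 we answer Hartshorne's question (Theorem~\ref{main}) and prove a sharper form for reduced schemes (Theorem~\ref{mainreduced}). The result on geometric links is Corollary~\ref{geometric}.

\section{Links, companions and $\tau$-submodules}

All modules are finitely generated and graded, and all maps have degree $0$. We fix $c$ with $2\leq c\leq n+1$. The codimension of a module is the height of its annihilator. A module is {\em pure} if all its associated primes have height $c$. A {\em complete intersection} is a quotient of $S$ by a regular sequence of forms. A general element of a $K$-vector space is one in a suitable non-empty Zariski open set.

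Two cases will be treated at the same time.

\medskip
{\em The general case.} Here $\Mc$ is the category of modules of codimension $\geq c$. We write $I\approx J$ if $I$ and $J$ are joined by a chain of elementary biliaisons.

\medskip
{\em The reduced case.} Here $K$ is algebraically closed of characteristic $0$ and $c\leq n$. The category $\Mc$ consists of the modules $M$ of codimension $\geq c$ with $PM_P=0$ for all primes $P$ of height $c$. We write $I\approx J$ if $I$ and $J$ are joined by a chain of elementary biliaisons between radical ideals on normal rings.

\medskip
A statement which mentions neither case holds in both. The ideals in a chain are always proper. In the reduced case we use Bertini's theorem freely, also in the following form: for a globally generated bundle of rank $r$ on a smooth variety, a general section has a smooth zero scheme, and $k\leq r$ general sections are dependent only in codimension $\geq r-k+1$.

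The category $\Mc$ is closed under submodules, quotients and finite direct sums. Let $\Cc\subset\Mc$ consist of $0$ and the Cohen--Macaulay modules of codimension $c$ in $\Mc$. Let $\Tc\subset \Cc$ consist of those modules which have a finite filtration whose factors are shifts of complete intersections of codimension $c$. Every $M\in\Mc$ is a module over a complete intersection $\Lambda\in\Cc$, defined by $c$ general forms of large degree in $\Ann M$.

We set $M^\vee=\Ext^c_S(M,S)$. This functor is left exact on $\Mc$. On $\Cc$ it is an exact duality which preserves $\Tc$.

Let $M\in\Mc$. We call $N\subset M$ a {\em $\tau$-submodule} if $N\in\Cc$, the module $M/N$ is pure, and $M^\vee\to N^\vee$ is surjective. Suppose that $M=R$ is a ring and that $N\iso N^\vee$ up to shift. Since $R^\vee$ is a shift of $\omega_R$, the last condition exhibits $N$ as an image of $\omega_R$. Thus $N$ is a symmetric $\tau$-ideal in the sense of \cite{GHHM}.

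The first part of the next lemma is known (\cite{KMMNP}, \cite{H2}).

\begin{Lemma}\label{twolinks}
Suppose that $I$ and $J$ differ by an elementary biliaison on $B=S/\cf$. Then both are directly linked to one ideal $I'$. In the reduced case, if $B$ is normal and $I,J$ are radical, then $I'$ can be taken radical and both links geometric.
\end{Lemma}

\begin{proof}
Let $\af=I/\cf$. Then $J/\cf=q\af$ for a homogeneous unit $q$ of the total ring of fractions of $B$. Since $B$ is generically Gorenstein, there is an ideal $\wf\subset\mm\af$ isomorphic to a shift of $\omega_B$. The rings $B/\wf$ and $B/q\wf$ are Gorenstein of dimension $\dim B-1$, see \cite[Proposition 3.3.18]{BH}. They link $\af$ and $q\af$ to the common companion $\wf:\af=q\wf:q\af$.

For the second assertion, let $V$ and $V'$ be the divisors defined by $\af$ and $q\af$. Take for $\wf$ the image of a general element of large degree in $\Hom_B(\omega_B,\af)$. It defines a divisor $V+W$, where $W$ is reduced and has no component in $V\cup V'$. The ideal $q\wf$ defines $V'+W$.
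\end{proof}

A {\em common hull} of two unmixed ideals $I$ and $J$ of height $c$ is a module $M$ which contains a shift of $S/I$ and a shift of $S/J$, each with a quotient which is zero or Cohen--Macaulay of codimension $c$. Such a module is pure.

\begin{Lemma}\label{hull}
Evenly linked ideals have a common hull.
\end{Lemma}

\begin{proof}
Having a common hull is a transitive relation: after a shift, form the pushout of two hulls along the cyclic module which they share.

Let $I$ and $J$ be linked to $I'$ by $\gf$ and $\gf'$, respectively. Choose a complete intersection $\Lambda=S/\ff$ of codimension $c$ with $\ff\subset\gf\cap\gf'$. By symmetry and transitivity it suffices to find a common hull of $I$ and $\ff:I'$.

Put $G=S/\gf$. Dualizing $\Lambda\to G$ gives an embedding $\iota\colon G(-j)\to\Lambda$ with image $0:_\Lambda\gf$. Its cokernel is a shift of $(\gf/\ff)^\vee$, which is zero or Cohen--Macaulay of codimension $c$. Since $\gf\subset I'$, we have $0:_\Lambda I'=\iota(0:_GI')=\iota(I/\gf)$. Hence there is an exact sequence
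\[
0\to (S/I)(-j)\to S/(\ff:I')\to\Lambda/\iota(G)\to 0,
\]
and $S/(\ff:I')$ is the desired hull.
\end{proof}

\section{Biliaison classes of modules}

In this section we adapt Rao's method of exchanging one section at a time \cite{R2}, and the use of rank one modules in \cite{CH}, to our two cases.

A {\em base} is a complete intersection $A$ of codimension $c-2$. In the reduced case we also require that $A_P$ is regular for all primes $P\subset A$ of height $\leq 2$.

\begin{Lemma}\label{base}
In the reduced case, let $\bfr$ be an ideal of height $\geq c-1$ such that $(S/\bfr)_P$ is regular or zero whenever $\height P\leq c$. Then $c-2$ general forms of large degree in $\bfr$ define a base.
\end{Lemma}

\begin{proof}
They define a scheme which is smooth outside $V(\bfr)$. Off a closed subset of $\PP^n$ of codimension $>c$, the scheme $V(\bfr)$ is smooth, with conormal bundle of rank $\geq c-1$. There the $c-2$ differentials are dependent only in codimension $\geq2$ in $V(\bfr)$, hence in codimension $>c$ in $\PP^n$.
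\end{proof}

In particular, in both cases every $M\in\Mc$ is a module over some base.

Let $A$ be a base. An $A$-module $E$ is {\em admissible} of rank $r\geq1$ if for all primes $P\subset A$ the following conditions hold:
\begin{enumerate}
\item[(i)] $E_P\iso A_P^r$ if $\height P\leq1$;
\item[(ii)] $\depth E_P\geq\min\{2,\height P-1\}$;
\item[(iii)] in the reduced case, $E_P\iso A_P^r$ or $E_P\iso PA_P\oplus A_P^{r-1}$ if $\height P=2$.
\end{enumerate}
Such a module is torsion-free. The determinant $(\bigwedge^rE)^{**}$ depends only on the restriction of $E$ to an open set with complement of codimension $\geq2$. It is therefore multiplicative on short exact sequences of admissible modules.

We call an admissible module {\em oriented} if its determinant is free and the module itself is not free of rank one. An oriented module of rank one embeds in its bidual, so it is a shift of a uniquely determined ideal $\af\subset A$. By (i) and (ii), $\af$ is unmixed of height $2$, and in the reduced case it is radical by (iii). Conversely, all such ideals are oriented.

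A {\em line module} is a maximal Cohen--Macaulay $A$-module satisfying (i) with $r=1$. In the reduced case it is free at all primes of height $2$.

\begin{Lemma}\label{general}
Let $E$ be admissible of rank $r$, and let $e\in E$ be a general element of large degree.
\begin{enumerate}
\item[(a)] If $0\to L\to E_1\to E\to0$ is exact and $L$ is a line module or a free module, then $E_1$ is admissible.
\item[(b)] If $r\geq2$, then $Ae$ is free of rank one, and $E/Ae$ is admissible and not free of rank one.
\item[(c)] If $r=1$, then $Ae$ is free of rank one. In the reduced case $A/\Ann(E/Ae)$ is regular at those of its primes which have height $\leq2$ in $A$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) We may assume that $L$ has rank one. Only (iii) needs an argument. If $A_P$ is regular of dimension $2$, then $\Ext^1(PA_P,A_P)$ has length one. So an extension of $PA_P$ by $A_P$ either splits or has a free middle term.

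(b), (c) Let $U$ be the set of primes other than $\mm A$ at which $E$ is free. On $U$ the elements of a fixed large degree generate $E$. By a dimension count, $e$ vanishes on $U$ only in codimension $\geq r$. Hence $Ae$ is free, and for $r\geq2$ the module $E/Ae$ satisfies (i). It satisfies (ii) by the depth lemma. It is not free of rank one, for otherwise $e$ would be a minimal generator of $E$.

In the reduced case the zero scheme of $e$ on the smooth part of $U$ is smooth. This gives (iii) and the last claim of (c) at the primes in $U$. Only finitely many primes $P$ of height $2$ lie outside $U$. At each of them $e$ has a unit coordinate in $A_P^{r-1}$ if $r\geq2$, and $e\notin P^2A_P$ if $r=1$. Both claims follow at these primes too.
\end{proof}

\begin{Proposition}\label{class}
One can assign to each oriented module $E$ a class $[E]$ for the relation $\approx$, with the following properties.
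\begin{enumerate}
\item[(a)] If $E$ is a shift of an ideal $\af$ of height $2$, then $[E]$ is the class of the preimage of $\af$ in $S$.
\item[(b)] If $F\subset E$ is free and $E/F$ is oriented, then $[E]=[E/F]$.
\item[(c)] Let $0\to L_i\to E_i\to E'\to0$ be exact for $i=1,2$, where $L_i$ is a line module, $E_i$ is oriented and $E'$ is admissible. Then $[E_1]=[E_2]$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Call a homogeneous element $e\in E$ {\em allowed} if $Ae$ is free of rank one and $E/Ae$ is oriented.

We begin with an observation. Let $E$ be oriented of rank $2$, let $e$ be allowed, and let $L\subset E$ be a line module with $L\cap Ae=0$. Write $E/Ae=\af(j)$. Then $L$ maps isomorphically onto $\cf(j)$ for an ideal $\cf\subset\af$. The ring $A/\cf$ is Cohen--Macaulay of dimension $\dim A-1$. It is generically Gorenstein because $\cf$ is principal in codimension one. Since $\af$ lies in no associated prime of $\cf$, we have
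\begin{equation}\label{exchange}
(\af/\cf)(j)\iso E/(L+Ae)\quad\text{and}\quad \cf=\Ann\big(E/(L+Ae)\big).
\end{equation}

In rank one we define $[E]$ by (a). In higher rank we set $[E]=[E/Ae]$ for an allowed element $e$, and we show by induction on the rank that the choice does not matter. Let $e_1,e_2$ be allowed and let $e$ be general of large degree. If the rank is at least $3$, then $e$ is allowed in $E$ and in $E/Ae_i$, and $e_i$ is allowed in $E/Ae$. Thus
\[
[E/Ae_i]=[E/(Ae_i+Ae)]=[E/Ae].
\]
If the rank is $2$, we apply \eqref{exchange} to the pairs $(Ae_i,e)$ and $(Ae,e_i)$. It shows that the ideals belonging to $E/Ae$ and $E/Ae_i$ differ by an elementary biliaison on $A/\cf$. In the reduced case $A/\cf$ is normal, by Lemma~\ref{general}(c) applied to $E/Ae_i$. So $[E]$ is well defined. Property (b) follows by induction on the rank of $F$, using Lemma~\ref{general}(a).

For (c), choose a general $e'\in E'$ of large degree and lifts $e_i\in E_i$ which are allowed. This is possible since $E_i\to E'$ is surjective. If $E'$ has rank $\geq2$, we apply induction to the sequences $0\to L_i\to E_i/Ae_i\to E'/Ae'\to0$. If $E'$ has rank one, then $E_i/(L_i+Ae_i)=E'/Ae'$ for both $i$. Now \eqref{exchange} and Lemma~\ref{general}(c) give the required biliaison.
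\end{proof}

\section{Removing a symmetric $\tau$-ideal}

For an $A$-module $M\in\Mc$ we identify $M^\vee$ with $\Ext^2_A(M,A)$, up to a fixed shift.

\begin{Proposition}\label{peel}
Let $I\subset J$ be unmixed ideals of height $c$ with $S/I\in\Mc$. Suppose that $J/I$ is a $\tau$-submodule of $S/I$ and is isomorphic to a shift of a complete intersection. Then $I\approx J$.
\end{Proposition}

\begin{proof}
Write $J=I+(s)$ with $\deg s=\sigma$, and $I:s=(g_1,\ldots,g_{c-1},h)$ with $h$ of least degree. Put $\gf=(g_1,\ldots,g_{c-1})$. In the reduced case we first add general multiples of $h$ to the $g_i$. Then $S/\gf$ is regular outside $V(h)$ by Bertini's theorem. It is also regular at the minimal primes of $I:s$, because this ideal is radical. So $S/\gf$ is normal.

Let $A$ be defined by $c-2$ general forms of large degree in $I\cap\gf$. It is a base, by Lemma~\ref{base} in the reduced case. At each minimal prime of $\gf$ these forms are part of a minimal system of generators of $\gf$. Since $S/\gf$ is Cohen--Macaulay, it follows that $L=\gf A$ is a line module. Put $\qf=L+hA$, $\bar I=IA$ and $\bar J=JA$.

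The dual $L^*=\Hom_A(L,A)$ is again a line module. Since $A/L$ is Gorenstein, $L^*/A=\Ext^1_A(A/L,A)$ is a shift of $A/L$, and so is $\qf/L$. Hence a shift $L_1$ of $L^*$ maps onto $\qf/L$, with a kernel $F_1$ which is free of rank one. The fiber product $D$ of $\qf$ and $L_1$ over $\qf/L$ fits into exact sequences
\[
0\to F_1\to D\to\qf\to0\quad\text{and}\quad 0\to L\to D\to L_1\to0.
\]
We also have the exact sequence
\[
0\to\qf\xrightarrow{\ (s,-1)\ }\bar I(\sigma)\oplus A\xrightarrow{\ (1,s)\ }\bar J(\sigma)\to0.
\]
The map $\Ext^1_A(\bar I(\sigma),A)\to\Ext^1_A(\qf,A)$ induced by $s$ is, up to shift, the map $(S/I)^\vee\to(J/I)^\vee$. It is surjective by assumption. Therefore $D$ is the pullback to $\qf$ of an extension
\[
0\to F_1\to E\to\bar I(\sigma)\oplus A\to0.
\]
It follows that $[E]=[\bar I]$, that $D\subset E$, and that $E/D\iso\bar J(\sigma)$. In particular $E/L$ contains $L_1$, with quotient $\bar J(\sigma)$.

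The module $L_1$ is generated by two elements. So it is the quotient of a free module $F$ of rank $2$ by a line module. We now apply Proposition~\ref{class}(c) three times, with $E'$ equal to $E/L$, to $L\oplus\bar J(\sigma)$ and to $L_1\oplus\bar J(\sigma)$. All modules involved are admissible by Lemma~\ref{general}(a), and we obtain
\[
[E]=[L\oplus E/L]=[L\oplus L_1\oplus\bar J(\sigma)]=[F\oplus\bar J(\sigma)]=[\bar J].\qedhere
\]
\end{proof}

\begin{Example}
The surjectivity of $(S/I)^\vee\to(J/I)^\vee$ is automatic in dimension $0$, but it cannot be omitted in general. In $K[x_0,\ldots,x_3]$ let $I=(x_0x_2,x_0x_3,x_1x_3)$ and $J=I+(x_1x_2)$. Then $J/I\iso(S/(x_0,x_3))(-2)$. The ideal $I$ is Cohen--Macaulay, whereas $J$ defines two skew lines. So $I$ and $J$ are not linked.
\end{Example}

We need Proposition~\ref{peel} for modules which are not cyclic. Let $M\in\Mc$ be a non-zero pure module over a base $A$, and let $\Omega$ be the kernel of a surjection from a free $A$-module onto $M$. Then $\Omega$ satisfies (i) and (ii), has free determinant, and is not free. Generators of $\Ext^1_A(\Omega,A)$ define an extension
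\begin{equation}\label{ntype}
0\to F\to E\to\Omega\to0
\end{equation}
with $F$ free and $\Ext^1_A(E,A)=0$. In the reduced case this $E$ is free in codimension $2$. So in both cases $E$ is oriented.

We set $\beta_A(M)=[E]$, for any sequence \eqref{ntype} with $F$ free and $E$ oriented. This is well defined. Indeed, the fiber product over $\Omega$ of two such modules is an extension of each of them by a free module, and $\Omega$ is unique up to free summands. If $M$ is a shift of $S/I$, then $\beta_A(M)$ is the class of $I$.

\begin{Corollary}\label{peelmodule}
Let $M\in\Mc$ be a module over a base $A$, and let $N\subsetneq M$ be a $\tau$-submodule with $N\in\Tc$. Then $\beta_A(M)=\beta_A(M/N)$.
\end{Corollary}

\begin{proof}
Let $N_1$ be the first step of a filtration of $N$. Since $N^\vee\to N_1^\vee$ is surjective, $N_1$ is a $\tau$-submodule of $M$. An element of $(N/N_1)^\vee$ lifts to an element of $M^\vee$ which is zero in $N_1^\vee$, hence to $(M/N_1)^\vee$. So $N/N_1$ is a $\tau$-submodule of $M/N_1$. By induction we may therefore assume that $N$ is a shift of a complete intersection.

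One free module mapping onto $M$ gives syzygy modules $\Omega\subset\Omega'$ of $M$ and $M/N$, with $\Omega'/\Omega=N$. Choose $E'\to\Omega'$ as in \eqref{ntype} with $\Ext^1_A(E',A)=0$, and let $E$ be the preimage of $\Omega$. Then $E'/E=N$. In the reduced case $N_P$ has length $\leq1$ at primes $P\subset A$ of height $2$, so $E$ satisfies (iii). Hence $E$ is oriented, $\beta_A(M)=[E]$ and $\beta_A(M/N)=[E']$.

By Lemma~\ref{general}(b), successive general elements of large degree span a free module $F\subset E$ such that $E/F$ is oriented of rank one. The module $E'/F$ satisfies (i) and (ii), is not free, and has the same bidual as $E/F$. Thus $E/F\subset E'/F$ is a shift of an inclusion $IA\subset JA$, where $I\subset J$ are unmixed of height $c$ and $J/I$ is a shift of $N$. In the reduced case $I$ is radical, and hence so is $J$. By Proposition~\ref{class}(b), $[E]$ and $[E']$ are the classes of $I$ and $J$.

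The connecting map $\Ext^1_A(\Omega,A)\to\Ext^2_A(N,A)$ is surjective by assumption, and it factors through $\Ext^1_A(E,A)$. The map $\Ext^1_A(E/F,A)\to\Ext^1_A(E,A)$ is surjective as well. Hence $\Ext^1_A(E/F,A)\to\Ext^2_A(N,A)$ is surjective. This says that $J/I$ is a $\tau$-submodule of $S/I$, and Proposition~\ref{peel} applies.
\end{proof}

\section{Cycles of complete intersections}

In this section $c\leq n$. Let $H$ be the group generated by the cycles in $\PP^n$ of the complete intersections in $\Cc$. In the reduced case, then, only reduced complete intersections are used. We recall that every cycle in $\PP^n$ is an integer combination of linear subspaces and of divisors of rational functions on subvarieties \cite[Example 1.9.3]{F}.

\begin{Proposition}\label{cycles}
Every cycle of codimension $c$ in $\PP^n$ belongs to $H$.
\end{Proposition}

In the general case this is classical. For the reduced case we need two lemmas. The proof of the first imitates the usual algorithm for intersection numbers of plane curves.

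\begin{Lemma}\label{planar}
In the reduced case, let $u,v$ be a regular sequence of forms in a base $A$. Then the cycle $z(u,v)$ of $A/(u,v)$ belongs to $H$.
\end{Lemma}

\begin{proof}
Suppose first that $A/(u)$ is normal. On this ring write $\dv v=\sum B_i$ with prime divisors $B_i$, repetitions allowed. By Bertini's theorem there are forms $p_i$ and $q_i$ with reduced divisors $B_i+B_i'$ and $B_i'+B_i''$, such that $\sum B_i''$ is reduced. By normality $v\prod(q_i/p_i)$ is a form, and its divisor is $\sum B_i''$. Hence $\dv v\in H$.

In general, let $\Sigma$ be the set of minimal primes $P$ of $(u,v)$ with $u,v\in P^2A_P$. We use induction on the sum $\lambda(u,v)$ of the multiplicities of $z(u,v)$ at these primes. Say $\deg u\geq\deg v$. After adding a general multiple of $v$ to $u$, the ring $A/(u)$ is reduced. Multiplying $v$ by a general form then preserves $\lambda$ and changes $z$ by an element of $H$. So we may assume that $\deg u=\deg v$ and that $u$ is general in the pencil. Then $\Sigma$ is exactly the set of primes of height $2$ in $A$ at which $A/(u)$ is singular. If $\lambda(u,v)=0$, the first paragraph applies.

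Otherwise let $P\in\Sigma$, and let $y\in P$ be a general form of large degree. Then $A/(y)$ is a normal domain, and $y$ lies in no other minimal prime of $(u,v)$. As $u$ is general in the pencil, we may assume that $u$ divides $v$ in the discrete valuation ring $A_P/(y)$. Thus $(u,y):v$ lies in no minimal prime of $(u,v)$, and in no minimal prime of $(u)$. Choose a form $b$ in this ideal outside all these primes, and write $bv=au+yw$. Then
\[
z(u,v)=z(u,y)+z(u,w)-z(u,b),
\]
where a constant form contributes $0$. We have $\lambda(u,y)=\lambda(u,b)=0$. The ideals $(u,w)$ and $(u,v)$ agree at the primes of $\Sigma\setminus\{P\}$, and $(u,w)$ has smaller colength at $P$. So $\lambda(u,w)<\lambda(u,v)$, and the induction is complete.
\end{proof}

\begin{Lemma}\label{moving}
In the reduced case, let $c\geq3$. Then every variety $Y\subset\PP^n$ of codimension $c$ is an integer combination of linear subspaces and of divisors of rational functions on varieties which satisfy $(R_1)$, that is, are regular in codimension one.
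\end{Lemma}

\begin{proof}
We first prove this, by induction on $d=\dim Y$ and for any codimension, allowing the combination to lie in a larger space $\PP^N\supset\PP^n$. Points are linear, so let $d\geq1$. Note that the cone over a variety of positive dimension with $(R_1)$ again satisfies $(R_1)$.

Suppose that $Y$ satisfies $(R_1)$. Form the cone over $Y$ with a new coordinate $t$, and let $\ell\in S$ be a general linear form. The divisor of $t/\ell$ is $Y$ minus the cone over $Y\cap V(\ell)$. Apply the induction hypothesis to $Y\cap V(\ell)$ and take cones.

For arbitrary $Y$, let $\tilde Y$ be the normalization and $\Hc$ the pullback of the hyperplane bundle. Embed $\tilde Y$ by a very ample power $\Hc^m$ in a linear space complementary to $\PP^n$. Let $W$ be the image of $\PP(\Hc\oplus\Hc^m)$, that is, the union of the lines joining the two images of each point of $\tilde Y$. The map onto $W$ is finite. The projections to the two linear spaces show that it is an isomorphism outside the singular locus of $Y$. This locus has codimension $\geq2$ in $W$, so $W$ satisfies $(R_1)$. On $W$ the divisor $\tilde Y-Y$ is linearly equivalent to $m-1$ times the union of the lines over a general divisor $D\in|\Hc|$. Since $D$ is normal and meets the preimage of the singular locus of $Y$ properly, the components of this union satisfy $(R_1)$ for the same reason. So does $\tilde Y$, and the previous paragraph applies.

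It remains to return to $\PP^n$. Project successively from general points onto the members of a flag $\PP^N\supset\PP^{N-1}\supset\cdots\supset\PP^n$. This fixes $Y$ and takes linear spaces to linear spaces. Each of the finitely many varieties carrying the functions has dimension $e=n-c+1\leq n-2$. In $\PP^k$ with $k>n$, its points on secant or tangent lines through a general point form a set of dimension at most $2e+1-k\leq e-2$. So each projection is finite on such a variety and is an isomorphism in codimension one. It therefore preserves $(R_1)$ and divisors of rational functions.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cycles}]
It suffices to show that $\dv\varphi\in H$ for a rational function $\varphi$ on a variety $W$ of codimension $c-1$. We may assume that there are a base $A$ and a regular form $u\in A$ such that $W$ is a component of multiplicity one of $A/(u)$. This is clear in the general case, and also for $c=2$, where $A=S$. Otherwise it follows from Lemmas~\ref{moving} and~\ref{base}.

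The graded total ring of fractions of $A/(u)$ is a product indexed by the components. So there are regular forms $v,w$ on $A/(u)$ such that $v/w$ equals $\varphi$ on $W$ and $1$ on the other components. Then $\dv\varphi=z(u,v)-z(u,w)$. This lies in $H$, by definition in the general case and by Lemma~\ref{planar} in the reduced case.
\end{proof}

\section{Filtrations by complete intersections}

The aim of this section is the following result.

\begin{Theorem}\label{filter}
For every $N\in\Cc$ there exists $T\in\Tc$ with $N\oplus T\in\Tc$.
\end{Theorem}

The related problem of generating Grothendieck groups of perfect modules by complete intersections was studied by Smoke \cite{Sm}. To pass from such groups to modules we use an argument of Thomason \cite{T}.

\begin{Lemma}\label{lift}
Let $M\to T$ be surjective, with $M\in\Mc$ and $T\in\Tc$. Then there is a map $T'\to M$ with $T'\in\Tc$ such that $T'\to T$ is surjective with kernel in $\Tc$.
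\end{Lemma}

\begin{proof}
Let $T_1$ be the first step of a filtration of $T$. Suppose the problem is solved for $M\to T/T_1$, and for the map from the preimage of $T_1$ onto $T_1$. By the snake lemma, the direct sum of the two solutions solves it for $T$. So we may assume that $T=S/\ff$ with $\ff=(f_1,\ldots,f_c)$.

Let $\bfr=\Ann(\ff M)$, and let $a_1,\ldots,a_c\in\bfr$ be general forms of large degree. Every sequence whose $i$th term is $f_i$ or $a_i$ is regular. Put
\[
\ff_j=(a_1f_1,\ldots,a_jf_j,f_{j+1},\ldots,f_c).
\]
Then $\ff_{j-1}/\ff_j$ is a shift of the complete intersection
\[
S/(a_1f_1,\ldots,a_{j-1}f_{j-1},a_j,f_{j+1},\ldots,f_c).
\]
Moreover $\ff_cM=0$. So $T'=S/\ff_c$, with $1$ mapped to a preimage of $1\in T$, is a solution provided that $T'\in\Mc$.

It remains to make $\ff_c$ radical in the reduced case. Let $\Sigma$ be the finite set of primes of height $c$ containing $\bfr$. Since $M\in\Mc$, each $P\in\Sigma$ satisfies $\bfr_P=PS_P$ and $\ff\not\subset P$. Assume for a moment that no $f_i$ lies in a prime of $\Sigma$. Then $\ff_c$ is radical at these primes. Every subsequence of $f_1,\ldots,f_c$ generates a radical ideal, because $\ff$ is radical. Hence outside $V(\bfr)$ any $c$ of the forms $f_i,a_i$ define a generically reduced scheme, and any $c+1$ of them define a set of codimension $>c$. Thus $\ff_c$ is radical.

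To achieve the assumption, we first perform the construction with $S$ in place of $\bfr$, using general forms $a_i$ for which all $a_if_i$ have the same degree. The resulting radical complete intersection ideal still lies in no prime of $\Sigma$. We replace $\ff$ by it, and take general linear combinations of its generators as the new $f_i$.
\end{proof}

Let $\Ec\subset\Cc$ be the class of direct summands of modules in $\Tc$.

\begin{Lemma}\label{twothree}
Let $0\to N_1\to N_2\to N_3\to0$ be exact with all terms in $\Cc$. If two terms lie in $\Ec$, then so does the third.
\end{Lemma}

\begin{proof}
If $N_1\oplus U_1$ and $N_3\oplus U_3$ lie in $\Tc$, then so does $N_2\oplus U_1\oplus U_3$.

Suppose that $N_2\oplus U_2$ and $N_3\oplus U_3$ lie in $\Tc$. Add $U_3$ to the last two terms and $U_2\oplus N_3$ to the first two. This reduces us to the case $N_2,N_3\in\Tc$. Apply Lemma~\ref{lift} to $N_2\to N_3$. The fiber product of $N_2$ and $T'$ over $N_3$ is isomorphic to $N_1\oplus T'$. It is also an extension of $N_2$ by $\Ker(T'\to N_3)$, so it lies in $\Tc$.

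The remaining case follows by duality.
\end{proof}

\begin{Lemma}\label{dense}
One has $\Ec=\Cc$.
\end{Lemma}

\begin{proof}
Let $\Lambda\in\Cc$ be a complete intersection. The $n$th syzygy module over $\Lambda$ of a $\Lambda$-module $M$ lies in $\Cc$, and we call $M$ {\em good} if it lies in $\Ec$. Direct summands of good modules are good. By Lemma~\ref{twothree}, if two terms of a short exact sequence of $\Lambda$-modules are good, then so is the third. By the same lemma, a $\Lambda$-module in $\Cc$ is good if and only if it lies in $\Ec$. Applying these two facts over a larger complete intersection to a truncated $\Lambda$-resolution of $M$, we see that goodness does not depend on $\Lambda$.

We show by induction on the dimension that all $M\in\Mc$ are good. By a prime filtration we may assume that $M=S/P$ with $\height P=k\geq c$. Take $k$ general forms of large degree in $P$, or the variables if $P=\mm$. They define a complete intersection $\Lambda'$, and the first $c$ of them define one in $\Cc$. The Koszul complex on the remaining forms shows that $\Lambda'$ is good. The $k$ forms generate $PS_P$, so $\Lambda'=S/(P\cap\bfr)$ with $\bfr\not\subset P$. In the exact sequence
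\[
0\to\Lambda'\to S/P\oplus S/\bfr\to S/(P+\bfr)\to0
\]
the last term is good by induction. Hence $S/P$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{filter}]
Identify $N,N'\in\Cc$ if $N\oplus T\iso N'\oplus T'$ for some $T,T'\in\Tc$, and let $\chi(N)$ be the class of $N$. By Lemma~\ref{dense} the classes form an abelian group under direct sum. We must show that $\chi=0$.

The first sentence in the proof of Lemma~\ref{twothree} shows that $\chi$ is additive on short exact sequences in $\Cc$. Inside the abelian category $\Mc$, the class $\Cc$ is closed under extensions and under kernels of surjections, and every object has a finite resolution by modules in $\Cc$. Under these conditions $K_0(\Cc)=K_0(\Mc)$, by the resolution theorem \cite[Theorem II.7.6]{W}. So $\chi$ extends to an additive function on $\Mc$. By the Koszul complex, it vanishes on all shifts of $S/P$ when $P$ is generated by at least $c$ independent linear forms.

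We show by descending induction on $k\geq c$ that $\chi$ vanishes on the modules in $\Mc$ of codimension $\geq k$. The case $k=n+1$ has just been settled. Let $k\leq n$. For a domain $B=S/P$ of codimension $k$ and a linear form $\ell\notin P$, induction gives $\chi(B(j))-\chi(B(j-1))=\chi((B/\ell B)(j))=0$. So in codimension $k$ the value of $\chi$ depends only on the cycle of the module.

If $k=c$, then Proposition~\ref{cycles} finishes the proof. If $k>c$, let $B$ be a domain of codimension $k-1$, and let $f,g\in B$ be non-zero forms of the same degree $e$. Then $B\in\Mc$ and
\[
\chi(B/fB)=\chi(B)-\chi(B(-e))=\chi(B/gB).
\]
Thus $\chi$ vanishes on divisors of rational functions and on linear subspaces, hence on all cycles of codimension $k$.
\end{proof}

\section{Comparison of the equivalence relations}

We now combine Corollary~\ref{peelmodule} with Theorem~\ref{filter}.

\begin{Proposition}\label{criterion}
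If $I$ and $J$ have a common hull $M\in\Mc$, then $I\approx J$.
\end{Proposition}

\begin{proof}
Let $R\subset M$ be the shift of $S/I$. Choose a surjection $F\to M$, where $F$ is free over a complete intersection in $\Cc$. The kernel $N$ of $R\oplus F\to M$ projects isomorphically onto $\Ker(F\to M/R)$. Since $M/R\in\Cc$, we have $N\in\Cc$, and $F^\vee\to N^\vee$ is surjective. So $N$ is a $\tau$-submodule of $R\oplus F$.

Choose $T\in\Tc$ with $N\oplus T\in\Tc$. The module $M_I=R\oplus F\oplus T$ has the two $\tau$-submodules $N\oplus T$ and $F\oplus T$. Both lie in $\Tc$, and the quotients are $M$ and $R$. Construct $M_J$ in the same way, and let $A$ be a base over which $M_I\oplus M_J$ is a module. By Corollary~\ref{peelmodule}, the classes of $I$ and $J$ are both equal to $\beta_A(M)$.
\end{proof}

\begin{Theorem}\label{main}
Let $K$ be an infinite field, and let $I,J\subset S$ be unmixed graded ideals of height $c\geq2$. The following conditions are equivalent:
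\begin{enumerate}
\item[(a)] $I$ and $J$ are evenly linked.
\item[(b)] $I$ and $J$ have a common hull.
\item[(c)] $I$ and $J$ are joined by a chain of elementary biliaisons.
\end{enumerate}
\end{Theorem}

\begin{proof}
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(a) are Lemma~\ref{hull}, Proposition~\ref{criterion} in the general case, and Lemma~\ref{twolinks}.
\end{proof}

A chain of links between radical ideals may pass through ideals which are not even generically Gorenstein. The hull obtained from it then has to be replaced.

\begin{Lemma}\label{reducedhull}
In the reduced case, two radical ideals which have a common hull have one in $\Mc$.
\end{Lemma}

\begin{proof}
Let $M$ be a common hull, with cyclic submodules $R_1$ and $R_2$. By Proposition~\ref{cycles} there are direct sums $T_i$ and $U_i$ of reduced complete intersections such that $Q_i=R_i\oplus T_i$ and $U_i$ have the same cycle. Both are torsion-free over one reduced complete intersection. Its graded total ring of fractions is a product of graded fields, each with a unit of degree one. Over this ring $Q_i$ and $U_i$ become isomorphic. After clearing denominators and shifting $U_i$, we get an embedding $Q_i\subset U_i$ with cokernel of codimension $>c$.

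Replace $M$ by $M\oplus T_1\oplus T_2$. Then $Q_i\subset M$, and $M/Q_i$ is zero or Cohen--Macaulay of codimension $c$. The pushout $N_i$ of $M$ and $U_i$ along $Q_i$ is an extension of $M/Q_i$ by $U_i$. So it is Cohen--Macaulay of codimension $c$, and $N_i/M=U_i/Q_i$. Choose a form $g$ which annihilates both modules $N_i/M$ and is regular on $M$. It is then regular on $N_i$. Inside $M[g^{-1}]$, the module $N=g^{-1}N_1$ contains $N_1$ and $N_2$. Each $N/N_i$ has codimension $>c$ and projective dimension $\leq c+1$.

Let $F$ be a free module over a reduced complete intersection of codimension $c$ which maps onto $N/M$. Using also the maps $U_i\to N_i/M\subset N/M$, put
\[
M'=\Ker(U_1\oplus U_2\oplus F\to N/M).
\]
Then $M'\in\Mc$ and $M'\cap U_1=Q_1$. The quotient $M'/Q_1$ is the kernel of the surjection $U_2\oplus F\to N/N_1$. It has projective dimension $\leq c$, so it lies in $\Cc$. Hence $M'/R_1\in\Cc$, and by symmetry $M'/R_2\in\Cc$.
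\end{proof}

\begin{Theorem}\label{mainreduced}
Let $K$ be algebraically closed of characteristic $0$, and let $V,V'\subset\PP^n$ be evenly linked reduced equidimensional subschemes of codimension $c\geq2$. Then there are reduced subschemes $V=V_0,V_1,\ldots,V_r=V'$ such that each $V_i$ differs from $V_{i-1}$ by an elementary biliaison on a normal arithmetically Cohen--Macaulay variety.
\end{Theorem}

\begin{proof}
Apply Lemma~\ref{hull}, Lemma~\ref{reducedhull}, and Proposition~\ref{criterion} in the reduced case.
\end{proof}

\begin{Corollary}\label{geometric}
Let $K$ be algebraically closed of characteristic $0$, and let $V,V'\subset\PP^n$ be unmixed subschemes of codimension $c\geq2$ which are generically complete intersections. If they are joined by a chain of links, then they are joined by a chain of geometric links of the same parity, in which all intermediate schemes are reduced.
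\end{Corollary}

\begin{proof}
Take $c$ general forms of large degree in the ideal of $V$. They generate it at its minimal primes, so by Bertini's theorem they link $V$ geometrically to a reduced scheme. Do the same for $V'$, twice if the given chain has odd length. The two reduced schemes obtained are evenly linked. Now apply Theorem~\ref{mainreduced} and Lemma~\ref{twolinks}.
\end{proof}

\begin{Example}
(a) Any two Cohen--Macaulay ideals $I$ and $J$ of height $c$ have the common hull $S/I\oplus S/J$, so the results of this section apply to them. In particular, over an algebraically closed field of characteristic $0$, every non-empty finite set of points in $\PP^n$, $n\geq2$, is obtained from a single point by elementary biliaisons on smooth arithmetically Cohen--Macaulay curves. Chains of this kind for general points in $\PP^3$ were studied in \cite{H1}.

\medskip
(b) Normal varieties do not suffice for non-reduced schemes. Let $V\subset\PP^3$ be defined by the square of the ideal of a point $p$. Locally at $p$, a biliaison on a smooth curve is a pair of complete intersection links, or it passes between a complete intersection and the empty scheme. The square of the maximal ideal of a regular local ring of dimension $3$ cannot be joined to a complete intersection by complete intersection links \cite{HU}. So every chain of biliaisons from $V$ to a reduced point uses a singular curve.
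\end{Example}

\end{document}
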